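\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Mart}{\mathbf{Mart}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\renewcommand{\d}{\,\mathrm d}

\begin{document}

\title[Un-inverted formulas and the Hamilton--Jacobi conjecture]{Un-inverted formulas and the Hamilton--Jacobi conjecture for non-convex multi-species spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

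\begin{abstract}
We consider multi-species spin glasses with arbitrary single-spin laws on $[-1,1]$ and a covariance function that need not be convex. We prove that the limit free energy is given by the un-inverted formulas conjectured by Chen, Issa and Mourrat. This limit was also expected to be the viscosity solution of a Hamilton--Jacobi equation. We show that this is false, already with two species. For $\pm1$ spins with arbitrary external fields, we prove that it is true, and that the Parisi measure is unique.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let the sites $1,\dots,N$ be divided into $D$ species $I_{N,1},\dots,I_{N,D}$, with $|I_{N,d}|/N\to\la_d>0$. The overlap of $\si,\si'\in[-1,1]^N$ is the vector $R_N(\si,\si')\in\R^D$ with coordinates $N^{-1}\sum_{i\in I_{N,d}}\si_i\si_i'$. The energy $H_N$ is a centered Gaussian field with
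\[
\E[H_N(\si)H_N(\si')]=N\xi(R_N(\si,\si')),
\]
where $\xi$ is an everywhere convergent power series with nonnegative coefficients and $\xi(0)=0$. \emph{We do not assume that $\xi$ is convex.} Under the reference measure $P_N$ the spins are independent, and those of species $d$ have law $\pi_d$, a probability measure on $[-1,1]$ other than a Dirac mass. The free energy is
\[
\bar F_N(t,0)=-\frac1N\E\log\int\exp\big(\sqrt{2t}H_N(\si)-Nt\xi(R_N(\si,\si))\big)\d P_N(\si).
\]

Let $\cQ$ be the set of bounded, right-continuous, increasing paths $[0,1)\to\R_+$; monotonicity is meant in the wide sense. For a path $q$ we write $\int g(q)=\int_0^1g(q(u))\d u$. Section~\ref{s.def} recalls the enriched free energy $\bar F_N(t,q)$, $q\in\cQ^D$. In \cite{CIM}, the path $q$ is encoded by the law of $q(U)$, with $U$ uniform on $[0,1]$. At $t=0$ the limit of $\bar F_N$ is $\psi(q)=\sum_d\la_d\psi_d(q_d)$, where $\psi_d$ is the cascade transform of $\pi_d$.

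Let $\fX$ be the set of functions $\chi(x)=\sum_d\la_d\chi_d(x_d)$ on $\R_+^D$, with each $\chi_d$ convex, increasing, $1$-Lipschitz and zero at the origin. With $\chi^*(p)=\sup_{x\in\R_+^D}\{p\cdot x-\chi(x)\}$, set
\[
S_t\chi(x)=\sup_{p\in\R_+^D}\{p\cdot x+t\xi(p)-\chi^*(p)\},\qquad
\psi_*(\chi)=\inf_{y\in\cQ^D}\Big\{\int\chi(y)-\psi(y)\Big\}.
\]
We call $T\in(0,\infty)^D$ \emph{admissible} for $(t,q)$ if $T_d\ge\|q_d\|_\infty+t\partial_d\xi(\la)$ for every $d$. Take $D$ independent filtrations, carrying Brownian motions $B_1,\dots,B_D$. Let $\Mart$ be the set of $\al=(\al_d)$ such that $\al_d$ is a $[-1,1]$-valued martingale for the $d$-th filtration, stopped at time $T_d$. Let $\phi_d(s,x)=\log\int e^{x\si-s\si^2}\d\pi_d(\si)$, and let $\phi_d^*$ be its convex conjugate in $x$. For $\al\in\Mart$, put
\begin{gather*}
\chi_\al(x)=\sum_d\la_d\int_0^{x_d}\E[\al_d(s)^2]\d s,\\
\cE(\al)=\sum_d\la_d\,\E\big[\phi_d^*(T_d,\al_d(T_d))-\sqrt2\,\al_d(T_d)B_d(T_d)\big]-\chi_\al(T).
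\end{gather*}

\begin{theorem}[Un-inverted formulas]\label{t.main}
For every $t\ge0$, $q\in\cQ^D$ and admissible $T$,
\begin{align}
\lim_{N\to\infty}\bar F_N(t,q)&=\min_{\chi\in\fX}\Big\{\int S_t\chi(q)-\psi_*(\chi)\Big\}\label{e.chi}\\
&=\min_{\al\in\Mart}\Big\{\cE(\al)+\int S_t\chi_\al(q)\Big\}.\label{e.mart}
\end{align}
\end{theorem}

Chen, Issa and Mourrat proved these formulas for convex $\xi$ \cite[Theorems~1.4 and~1.5]{CIM}, and conjectured them in general. They allow all bounded martingales. This gives the same infimum, because $\phi_d^*=\infty$ off $[-1,1]$ and stopping decreases $\chi_\al$.

Their conjecture comes with two further predictions. The first is that the minimizer in \eqref{e.mart} is unique. The second is that the formulas represent the viscosity solution $f$ of
\begin{equation}\label{e.hj}
\partial_tf-\int\xi(\partial_qf)=0,\qquad f(0,\cdot)=\psi.
\end{equation}
The identity $\lim\bar F_N=f$ is the Hamilton--Jacobi conjecture \cite{Mou21,Mou22,Mou23}, of which the inequality $\ge$ is known. Both predictions fail in general.

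\begin{theorem}[Counterexamples]\label{t.counter}
\leavevmode
\begin{enumerate}
\item There is a model with $D=2$ and $\xi(x)=c_1x_1x_2+c_2x_2^2+c_3x_1^k$ such that
\[
f(1,0)<\lim_{N\to\infty}\bar F_N(1,0).
\]
There is also such a model with $D=3$ and $\xi$ a quadratic form.
\item Let $\xi(x)=x_1x_2$, $\la_1=\la_2$, $T_1=T_2$, $q=0$, and let $\pi_1=\pi_2$ be uniform on $\{0,1\}$. For large $t$, the minimizer in \eqref{e.mart} is not unique.
\end{enumerate}
\end{theorem}

Two species is the least possible number, since $\xi$ is convex on $\R_+$ when $D=1$. On the other hand, both predictions hold for Ising spins. Set
\[
\cJ_{t,q}(q',p)=\psi(q')+\int p\cdot(q-q')+t\int\xi(p),
\]
and call $(q',p)$ a \emph{critical point} if $p=\partial\psi(q')$ and $q'=q+t\nabla\xi(p)$.

\begin{theorem}[Ising spins with external fields]\label{t.ising}
Suppose that every $\pi_d$ is supported on $\{-1,1\}$, and let $t\ge0$, $q\in\cQ^D$.
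\begin{enumerate}
\item The limit of $\bar F_N(t,q)$ is the largest value of $\cJ_{t,q}$ at a critical point. Exactly one critical point $(\bar q,\bar p)$ has this value. The only minimizer in \eqref{e.mart} is the martingale $\al^{\bar q}$ defined in \eqref{e.pde}.
\item We have $\lim_{N\to\infty}\bar F_N(t,q)=f(t,q)$.
\end{enumerate}
\end{theorem}

For convex $\xi$ and $q=0$, the law of $\bar q(U)$ is the unique Parisi measure of \cite[Theorem~1.2]{CIM}. Part (1) thus removes the convexity assumption from that theorem for $\pm1$ spins. We do not know whether $\lim\bar F_N=f$ holds for $\xi(x)=x_1x_2$ with arbitrary $\pi_1,\pi_2$.

\bigskip
\noindent\textbf{Proof ideas.}
As in \cite{BM,CHI}, we fix the empirical law of the spins in each species. The main new step towards Theorem~\ref{t.main} is that the constrained initial condition is convex in the path, whatever this law. We derive this from Bochner's identity, applied to vector fields that are triangular backwards in time, like the Knothe--Rosenblatt map. This structure is preserved when one conditions on the past. We then follow the scheme of \cite{CIM2}, which pairs convexity with a critical-point representation and the Hamilton--Jacobi lower bound. A fixed-point argument produces the optimal martingale.

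For biased Ising spins, $\psi$ itself need not be convex \cite[Section~6]{Mou21}. We show that it is convex in $\log q$. Since $\xi$ is convex in $\log p$, every critical value is then a lower bound for \eqref{e.mart}.

The counterexamples use small species with values in $\{0,1\}$ to create two coexisting phases. The resulting corner of the free energy violates the chord condition that a viscosity solution must satisfy, which is the analogue of Oleinik's entropy condition.

\bigskip
\noindent\textbf{Related works.}
Un-inverted formulas originate in \cite{Mou25,Issa}. For non-convex $\xi$, the Hamilton--Jacobi conjecture was proved for centered Ising spins in \cite{CIM2}, using the convexity of $\psi$ (see also \cite{Ho1}), and for spherical spins in \cite{CM2}. Boursier and Mourrat \cite{BM} proved Theorem~\ref{t.main} for $\pm1$ spins with external fields. They obtained convexity and the Hamilton--Jacobi equation at \emph{fixed} magnetization.

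For general vector spins, Ho \cite{Ho2} proved that the free energy converges, so that the limit is a critical value by \cite{CM}. Chen, Ho and Issa \cite{CHI} identified the limit as a minimum, over the empirical law, of an entropy plus the solution of a constrained equation. They list the Hamilton--Jacobi conjecture as open. They state it for matrix-valued paths, while we use the multi-species form \eqref{e.hj} of \cite{CIM,CIM2}.

Our proof of convexity uses the log-concavity of the fields given the spin, which \cite{BM,CHI,Ho2} exploit following Aronow and Lopatto. The analysis of a Hessian through signs and row sums in Section~\ref{s.ising} is adapted from \cite{CIM2}, and the monotonicity behind it goes back to \cite{Pan05}.

\bigskip
\noindent\textbf{Organization of the paper.}
Section~\ref{s.def} collects definitions and the results we quote. Section~\ref{s.var} studies the variational problems, and Section~\ref{s.convex} proves convexity under the constraint. Theorems~\ref{t.main}, \ref{t.ising} and~\ref{t.counter} are proved in Sections~\ref{s.main}, \ref{s.ising} and~\ref{s.counter} respectively.

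\section{The enriched free energy}\label{s.def}

\subsection{Definition}
Let $q$ be a step path, equal to $q_k$ on $[\zeta_k,\zeta_{k+1})$, where $0=\zeta_0<\dots<\zeta_{K+1}=1$. Let $(v_\omega)_{\omega\in\N^K}$ be the Poisson--Dirichlet cascade with these parameters. Let $W$ be an independent centered Gaussian field with covariance $Nq_{\omega\wedge\omega'}\cdot R_N(\si,\si')$, where $\omega\wedge\omega'$ is the depth of the last common ancestor. For any nonzero finite measure $P_N$ on $[-1,1]^N$, set
\begin{multline*}
\bar F_N(t,q)=-\frac1N\E\log\int\sum_\omega v_\omega\exp\Big(\sqrt{2t}H_N(\si)-Nt\xi(R_N(\si,\si))\\
+\sqrt2\,W(\si,\omega)-Nq_K\cdot R_N(\si,\si)\Big)\d P_N(\si).
\end{multline*}
This is Lipschitz in $(t,q)\in\R_+\times L^1$, uniformly in $N$, and is extended by continuity. With $\langle\cdot\rangle$ the Gibbs measure, the derivative $\partial_q\bar F_N$ on the $k$-th step is the mean of $R_N(\si,\si')$ under $\E\langle\cdot\rangle$ given $\omega\wedge\omega'=k$. That event has probability $\zeta_{k+1}-\zeta_k$. The derivative is continuous in $q$. See \cite{CM,DM} for these facts.

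\subsection{One species}
Here $\pi$ is any nonzero finite measure on $[-1,1]$ and we drop the index $d$. For $y\in\cQ$ bounded by $T$, let $\zeta(s)=|\{u:y(u)\le s\}|$, and define
\begin{equation}\label{e.pde}
\begin{gathered}
\partial_s\Phi+\partial_x^2\Phi+\zeta(\partial_x\Phi)^2=0,\qquad \Phi(T,\cdot)=\phi(T,\cdot),\\
\mathrm dX_s=2\zeta(s)\al^y(s)\d s+\sqrt2\d B_s,\qquad X_0=0,\qquad \al^y(s)=\partial_x\Phi(s,X_s).
\end{gathered}
\end{equation}
Then $\psi(y)=-\Phi(0,0)$, and $\psi$ is $1$-Lipschitz in $L^1$. Enlarging $T$ leaves $\psi(y)$ unchanged and merely prolongs $\al^y$. Write $\chi^y=\chi_{\al^y}$. We use the following standard facts; see \cite[Section~3 and Proposition~8.1]{CIM} and \cite{AC}.
\begin{enumerate}
\item[(F1)] $\psi(y)=\min_\al\{\cE(\al)+\int\chi_\al(y)\}$, and $\al^y$ is the only minimizer.
\item[(F2)] As a function of the law of $y(U)$, $\psi$ has derivative $\chi^y$, and is strictly concave unless $\pi$ is carried by one point. As a function of the path, its derivative is $\partial\psi(y)=(\chi^y)'\circ y$.
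\item[(F3)] We have $0\le\partial_x^2\Phi\le1$ and $(\chi^y)''(s)=2\E[\partial_x^2\Phi(s,X_s)^2]$ on $[0,T]$. The latter is positive unless $\pi$ is carried by one point. The function $(\chi^y)'$, in the uniform norm, and the law of $X_T$ depend continuously on $y\in L^1$, and on the weights of $\pi$ if its support is finite.
\end{enumerate}
With several species, $\al^y=(\al_d^{y_d})_d$ and $\chi^y=\chi_{\al^y}$. We write $[0,T]=\prod_d[0,T_d]$ and $[0,\la]=\prod_d[0,\la_d]$. The set $\cQ_T$ of paths in $\cQ^D$ with values in $[0,T]$ is compact in $L^1$.

\subsection{Two results on non-convex models}
Equation \eqref{e.hj} is posed on the closure $\cQ_2^D$ of $\cQ^D$ in $L^2$, as in \cite{CX,CIM2}. Its nonlinearity is extended to a Lipschitz function $\mathsf H$ on $L^2$ with two properties. First, $\mathsf H(p)=\int\xi(p)$ for $p\in\cQ^D$ with values in $[0,\la]$. Second,
\begin{equation}\label{e.mono}
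\int(p'-p)\cdot\kappa\ge0\ \text{ for all }\kappa\in\cQ_2^D\quad\Longrightarrow\quad\mathsf H(p')\ge\mathsf H(p).
\end{equation}
A function $g$ is a subsolution if $\partial_t\varphi\le\mathsf H(\partial_q\varphi)$ at every local maximum of $g-\varphi$ in $(0,\infty)\times\cQ_2^D$, for smooth $\varphi$. Supersolutions are defined symmetrically. Lipschitz sub- and supersolutions obey the comparison principle \cite{CX}. Suppose that a Lipschitz function is Gateaux differentiable and satisfies the equation, and that its gradient is an increasing path in $[0,\la]$. By \eqref{e.mono} it is a viscosity solution; we call it \emph{classical}.

\begin{theorem}[{\cite[Theorem~1.1]{Mou23}, \cite{CX}}]\label{t.lower}
Let $P_N$ be arbitrary nonzero finite measures on $[-1,1]^N$. If $\bar F_N(0,\cdot)$ converges pointwise along a sequence of sizes, then along this sequence $\liminf\bar F_N$ is at least the solution of \eqref{e.hj} started from that limit.
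\end{theorem}

To match the setting of \cite{Mou23}, place each species in its own row of a $D\times N$ matrix. Overlap matrices are then diagonal.

\begin{theorem}[{\cite{CM}, \cite[Theorem~1.1]{Ho2}}]\label{t.crit}
Let $n\la\in\N^D$. Let $P^{(n)}$ be a nonzero finite measure on a block of $n$ spins, of which $n\la_d$ have species $d$, and let $\psi^{(n)}$ be the associated function $\bar F_n(0,\cdot)$. Take $P_N=(P^{(n)})^{\otimes N/n}$. Along multiples of $n$,
\[
\lim_{N\to\infty}\bar F_N(t,q)=\psi^{(n)}(q')+\int p\cdot(q-q')+t\int\xi(p)
\]
for some $q',p\in\cQ^D$ with $p=\partial\psi^{(n)}(q')$ and $q'=q+t\nabla\xi(p)$.
\end{theorem}

Here each block is viewed as one vector spin. The covariance depends on the overlap matrix only through its traces over the species. The matrix path $q'$ of \cite{CM} is therefore a multiple of the identity on each species, which gives the statement above. Note that $p$ takes values in $[0,\la]$.

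\section{The variational problems}\label{s.var}

Fix $(t,q)$ and an admissible $T$, and write $G(\al)=\cE(\al)+\int S_t\chi_\al(q)$. For $\chi\in\fX$, let
\[
\chi_T^*(p)=\max_{x\in[0,T]}\{p\cdot x-\chi(x)\},\qquad c_T(\chi)=\max_{y\in\cQ_T}\Big\{\psi(y)-\int\chi(y)\Big\}.
\]
For $x$ in the range of $q$, we have
\begin{equation}\label{e.local}
S_t\chi(x)=\max_{p\in[0,\la]}\{p\cdot x+t\xi(p)-\chi_T^*(p)\}.
\end{equation}
Indeed, $\chi^*=\infty$ off $[0,\la]$. Moreover $\chi^*\ge\chi_T^*$, with equality if $p_d\le\la_d\chi_d'(T_d-)$ for all $d$. Beyond this threshold, the expression in \eqref{e.local} has $p_d$-derivative $x_d+t\partial_d\xi(p)-T_d\le0$.

\begin{lemma}\label{l.equiv}
The minima in \eqref{e.chi} and \eqref{e.mart} are attained, the second at some $\al^y$ with $y\in\cQ_T$. Both equal
\begin{equation}\label{e.g}
g:=\inf_{\chi\in\fX}\Big\{\int S_t\chi(q)+c_T(\chi)\Big\}.
\end{equation}
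\end{lemma}

\begin{proof}
We have $c_T(\chi)\le-\psi_*(\chi)$. Equality holds if each $\chi_d$ has slope $1$ beyond $T_d$, since $\psi_d$ is $1$-Lipschitz. Changing $\chi$ in this way affects neither $c_T(\chi)$ nor \eqref{e.local}. So the infima in \eqref{e.chi} and \eqref{e.g} agree, and one is attained if the other is. By (F1), $c_T(\chi_\al)\le\cE(\al)$, so $g\le\inf G$.

Given $\chi$, let $y$ attain $c_T(\chi)$. Perturb the law of each $y_d(U)$ towards a Dirac mass at $x_d$, where $x\in[0,T]$. By (F2), $(\chi^y-\chi)(x)\le\int(\chi^y-\chi)(y)$. By (F1), this reads $\chi^y+\cE(\al^y)\le\chi+c_T(\chi)$ on $[0,T]$. Hence $G(\al^y)\le\int S_t\chi(q)+c_T(\chi)$ by \eqref{e.local}. Finally, $y\mapsto G(\al^y)$ is continuous on $\cQ_T$ by (F1) and (F3), so it attains its minimum.
\end{proof}

\begin{lemma}[Fixed point]\label{l.fixed}
Let $y\mapsto\chi_y$ map $\cQ_T$ to $\fX$, with $(y,x)\mapsto\nabla\chi_y(x)$ continuous on $\cQ_T\times[0,T]$. There is $q'\in\cQ_T$ such that, with $\chi=\chi_{q'}$ and $p=\nabla\chi(q')$,
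\begin{equation}\label{e.fixed}
S_t\chi(q)=\chi(q')+p\cdot(q-q')+t\xi(p)\quad\text{a.e. on }[0,1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda_y(x,z)=\chi_y(z)+\nabla\chi_y(z)\cdot(x-z)+t\xi(\nabla\chi_y(z))$. For $\chi=\chi_y$, the maximum in \eqref{e.local} can be restricted to $p_d\le\partial_d\chi(T)$, as we saw. It can also be restricted to $p_d\ge\partial_d\chi(0)$, since $\chi_T^*$ is constant in $p_d$ below this value. Thus $S_t\chi_y(x)=\max_{z\in[0,T]}\Lambda_y(x,z)$.

Consider the compact convex set of laws $\gamma$ of pairs $(x,z)\in[0,T]^2$ with $x$ distributed as $q(U)$. Let $y(\gamma)\in\cQ_T$ be the path such that $y_d(U)$ has the law of $z_d$ for each $d$. Map $\gamma$ to the set of maximizers of $\gamma'\mapsto\int\Lambda_{y(\gamma)}\d\gamma'$. This correspondence has nonempty convex values and a closed graph, so it has a fixed point $\gamma$ by the Kakutani--Fan--Glicksberg theorem. With $q'=y(\gamma)$, we have $\int\Lambda_{q'}\d\gamma=\int S_t\chi_{q'}(q)$.

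Apart from terms involving a single coordinate, $\Lambda_{q'}$ is a sum of products of nonnegative increasing functions of single coordinates. Given the marginals, the mean of such a product is largest for the comonotone coupling. Therefore $\int\Lambda_{q'}(q,q')\ge\int S_t\chi_{q'}(q)$. The reverse inequality holds pointwise, and \eqref{e.fixed} follows.
\end{proof}

\section{Convexity at fixed spin distribution}\label{s.convex}

In this section there is one species and $\pi$ has finite support. Let $\rho\ll\pi$ be a probability measure with support $\Sigma$. For $h:\Sigma\to\R$, a superscript $h$ refers to the reference measure $e^h\mathbf 1_\Sigma\,\pi$. Following \cite{CHI}, define
\[
\psi^\rho(y)=\sup_h\{\psi^h(y)+\rho(h)\},\qquad \rho(h)=\int h\d\rho .
\]
This function is $1$-Lipschitz in $L^1$.

\begin{lemma}\label{l.mult}
The supremum is attained at some $h=h(y)$, unique up to constants and continuous in $y$. Let $\langle\cdot\rangle_T$ be the probability measure on $\Sigma$ proportional to $e^{X_T\si-T\si^2+h(\si)}\pi$, where $X$ is associated with $(y,h)$. The maximizer is characterized by $\E\langle\cdot\rangle_T=\rho$. If $\al^{y,\rho}$ is the associated martingale, $\chi^{y,\rho}=\chi_{\al^{y,\rho}}$ and $c=\psi^\rho(y)-\int\chi^{y,\rho}(y)$, then
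\begin{equation}\label{e.mult}
\cE(\al^{y,\rho})\le c\qquad\text{and}\qquad\psi^\rho(y')\le c+\int\chi^{y,\rho}(y')\quad\text{for all }y'\le T.
\end{equation}
\end{lemma}

\begin{proof}
By \cite{AC}, $-\psi^h(y)$ is the maximum over adapted controls $v$ of
\[
\E\Big[\phi^h\Big(T,\sqrt2B_T+2\int_0^T\zeta v\Big)-\int_0^T\zeta v^2\Big],
\]
and the martingale of \eqref{e.pde} is optimal. So $h\mapsto\psi^h(y)$ is strictly concave modulo constants, with supergradient $-\E\langle\cdot\rangle_T$. This supergradient is continuous in $h$, hence is the gradient. Since $|\psi^h(y)-\psi^h(0)|\le T$, the maximization is coercive modulo constants, uniformly in $y\le T$. This proves the first assertions.

Write $\al=\al^{y,\rho}$, so that $\al(T)=\langle\si\rangle_T$. For every $h'$ and $x$, Jensen's inequality gives
\[
\phi^{h'}(T,x)\ge\phi^h(T,X_T)+(x-X_T)\al(T)+\langle h'-h\rangle_T.
\]
Hence $\phi^{h'*}(T,\al(T))\le\phi^{h*}(T,\al(T))+\langle h-h'\rangle_T$. Taking expectations,
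\[
\cE^{h'}(\al)+\rho(h')\le\cE^h(\al)+\rho(h)=c.
\]
The choice $h'=0$ gives the first part of \eqref{e.mult}, as $\phi\ge\phi^0$. The second part follows by applying (F1) to each $\psi^{h'}(y')$.
\end{proof}

\begin{proposition}\label{p.convex}
The function $\psi^\rho$ is convex on $\cQ$. With $p^y=(\chi^{y,\rho})'\circ y$, we have
\begin{equation}\label{e.subgrad}
\psi^\rho(y')\ge\psi^\rho(y)+\int p^y(y'-y)\qquad\text{for all }y,y'\in\cQ.
\end{equation}
\end{proposition}

\begin{proof}
The function $\psi^{h(y)}+\rho(h(y))$ touches $\psi^\rho$ from below at $y$, where its derivative is $p^y$. So \eqref{e.subgrad} follows from convexity. By density, it suffices to prove convexity among step paths with fixed $0<\zeta_1<\dots<\zeta_{K+1}=1$ and values $0=y_0<y_1<\dots<y_K$.

\medskip\noindent\emph{Step 1: reduction to an inequality.}
Let $s_k=\beta_k^2=2(y_k-y_{k-1})$. With $Z$ a standard Gaussian, define the convex functions
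\[
\Phi_K(x)=\log\sum_{\si\in\Sigma}e^{\si x+h(\si)},\qquad\Phi_{k-1}(x)=\zeta_k^{-1}\log\E e^{\zeta_k\Phi_k(x+\beta_kZ)}.
\]
Absorbing $\log\pi(\si)-y_K\si^2$ into $h$, we see that $-\psi^\rho$ is the sum of an affine function of $s$ and of $\mathcal G(s)=\min_h\{\Phi_0(0)-\rho(h)\}$. We must show that $\mathcal G$ is concave.

Fix $s$ and the optimal $h$. Let $(x_1,\dots,x_K,\si)$ have density proportional to
\[
\exp\Big(-\frac12\sum_{j}z_j^2-\sum_{j}(\zeta_{j+1}-\zeta_j)\Phi_j(x_j)+\si x_K+h(\si)\Big),\qquad z_j=\frac{x_j-x_{j-1}}{\beta_j},
\]
where $x_0=0$ and the sums run over $1\le j\le K$. This is a Markov chain: the $k$-th Gaussian step is tilted by $e^{\zeta_k(\Phi_k(x_k)-\Phi_{k-1}(x_{k-1}))}$. Let $\E_k$ be the conditional expectation given $x_1,\dots,x_k$, with $\E_0=\E$ and $\E_{K+1}$ the identity, and let $\Delta_k=\E_k-\E_{k-1}$. We have $\E_j\si=\Phi_j'(x_j)$, so integration by parts gives
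\begin{align*}
c_j:=\beta_j^{-1}\E[\si z_j]&=\E\si^2-\sum_{k=j}^K(\zeta_{k+1}-\zeta_k)\E(\E_k\si)^2\\
&=\zeta_j\E(\E_j\si)^2+\sum_{k=j+1}^{K+1}\zeta_k\E(\Delta_k\si)^2.
\end{align*}

Take $b\in\R^K$ and $a:\Sigma\to\R$, and move along the line $s_j+2\eps\beta_jb_j$, $h+\eps a$. At $\eps=0$, the first two derivatives of $\beta_j$ are $b_j$ and $-b_j^2/\beta_j$. Differentiating the recursion twice, we find that the second derivative of $\Phi_0(0)$ is
\[
Q-\sum_jb_j^2c_j,\qquad Q=\sum_{k=1}^{K+1}\zeta_k\E(\Delta_kV)^2,\qquad V=\si\,b\cdot z+a(\si).
\]
It suffices to find, for each $b$, some $a$ for which this is nonpositive. Indeed, on every line the continuous function $\mathcal G$ is then touched from above, at every point, by a function with nonpositive second derivative there.

Choose $a$ to minimize $Q$, and let $Y=\sum_k\zeta_k\Delta_kV$. Minimality means that $\E[Y\mid\si]=0$. Set $Q^*(Y)=\sum_{k=1}^{K+1}\zeta_k^{-1}\E(\Delta_kY)^2$. Then $Q=Q^*(Y)=\E[Y\si\,b\cdot z]$. We are thus reduced to proving that
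\begin{equation}\label{e.dual}
2\E[Y\si\,b\cdot z]\le Q^*(Y)+\sum_jb_j^2c_j\qquad\text{for all }Y\in L^2\text{ with }\E[Y\mid\si]=0.
\end{equation}

\medskip\noindent\emph{Step 2: triangular fields.}
Call $w=(w_1,\dots,w_K)$ triangular if each $w_j$ is a smooth, compactly supported function of $(x_j,\dots,x_K,\si)$. Define its divergence $\delta w$ by $\E[\varphi\,\delta w]=\E[w\cdot\nabla_x\varphi]$ for test functions $\varphi(x,\si)$. Then $\E[\delta w\mid\si]=0$.

Suppose that $\varphi\in L^2$ is orthogonal to all these divergences. Using $w_1$ alone shows that $\partial_1\varphi=0$ weakly. Thus $\varphi$ does not depend on $x_1$, and using $w_2$ alone gives $\partial_2\varphi=0$. Continuing, we find that $\varphi$ depends only on $\si$. By density, it is enough to prove \eqref{e.dual} for $Y=\delta w$.

\medskip\noindent\emph{Step 3: Bochner's identity.}
For a density $e^{-W}$ and a vector field $w$, this identity reads
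\[
\E(\delta w)^2=\E\Big[w\cdot\nabla^2W\,w+\sum_{i,j}\partial_iw_j\,\partial_jw_i\Big].
\]
For $k\le K$, the variable $\E_kY$ is the divergence of $(\E_kw_1,\dots,\E_kw_k)$ for the law of $(x_1,\dots,x_k)$. Up to a constant, the potential of this law is
\[
W=\frac12\sum_{j\le k}z_j^2+\sum_{j<k}(\zeta_{j+1}-\zeta_j)\Phi_j(x_j)-\zeta_k\Phi_k(x_k).
\]
By the Markov property, $\E_kw_j$ depends only on $(x_j,\dots,x_k)$. So the Jacobian is triangular, and the double sum in Bochner's identity is a sum of squares. These fields are bounded, with derivatives of polynomial growth, which justifies the identity. Writing $v_j=(w_j-w_{j-1})/\beta_j$ with $w_0=0$, we get
\[
\E(\E_kY)^2\ge\E\Big[\sum_{j\le k}(\E_kv_j)^2+\sum_{j<k}(\zeta_{j+1}-\zeta_j)\Phi_j''\,(\E_kw_j)^2-\zeta_k\Phi_k''\,(\E_kw_k)^2\Big],
\]
where $\Phi_j''=\Phi_j''(x_j)$. Conditioning on $\si$ gives the same bound for $k=K+1$, with $j\le K$ and without the last term.

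We have $Q^*(Y)=\sum_k\kappa_k\E(\E_kY)^2$, where $\kappa_k=\zeta_k^{-1}-\zeta_{k+1}^{-1}$ for $k\le K$ and $\kappa_{K+1}=1$. Observe that
\[
(\zeta_{j+1}-\zeta_j)\sum_{k>j}\kappa_k=\kappa_j\zeta_j,\qquad\E[\Phi_j''(\E_kw_j)^2]\ge\E[\Phi_j''(\E_jw_j)^2]\quad(k>j).
\]
Hence the terms containing $\Phi_j''$ have a nonnegative total, and
\[
Q^*(Y)\ge\sum_j\sum_{k\ge j}\kappa_k\E(\E_kv_j)^2=\sum_j\Big(\zeta_j^{-1}\E(\E_jv_j)^2+\sum_{k>j}\zeta_k^{-1}\E(\Delta_kv_j)^2\Big).
\]
On the other hand,
\[
\E[Y\si z_j]=\E[\si v_j]=\E[\E_j\si\,\E_jv_j]+\sum_{k>j}\E[\Delta_k\si\,\Delta_kv_j].
\]
Multiply by $2b_j$, apply $2AB\le\zeta A^2+\zeta^{-1}B^2$ to each term, and sum over $j$. This gives \eqref{e.dual}.
\end{proof}

\section{Proof of the un-inverted formulas}\label{s.main}

By Lemma~\ref{l.equiv}, we must show that $\bar F_N(t,q)\to g$, and we may take $T$ as large as we wish. By Gaussian interpolation, changing the covariance of the enriched Hamiltonian by at most $\eps N$ changes $\bar F_N$ by $O(\eps)$. This applies when we round the spins to a grid of mesh $\eps$, and when we delete or relabel $\eps N$ sites. Formula \eqref{e.g} involves $\psi_d$ only on paths bounded by $T_d$. Writing \eqref{e.local} in the variables $p_d/\la_d$, we see that $g$ is continuous under the same operations, and in $q$.

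We may therefore assume that each $\pi_d$ has finite support, that $q$ is a step path, and that $\la$ is rational. We may also take $N$ along the multiples of any fixed integer, with $|I_{N,d}|=N\la_d$. For $\rho=(\rho_d)$, we write $\psi^\rho=\sum_d\la_d\psi_d^{\rho_d}$, $\al^{y,\rho}=(\al_d^{y_d,\rho_d})_d$, $\chi^{y,\rho}=\chi_{\al^{y,\rho}}$ and $p^y=\nabla\chi^{y,\rho}(y)$. Relations \eqref{e.mult} and \eqref{e.subgrad} then hold with several species.

\begin{lemma}\label{l.block}
Suppose that $\rho_d$ and $\pi_d$ have the same support for each $d$. Let $A$ be the set of configurations of $n$ spins in which the empirical law of each species $d$ is within $n^{-1/4}$ of $\rho_d$. Take $P^{(n)}=\mathbf 1_AP_n$. As $n\to\infty$, uniformly over $y\in\cQ_T$, we have $\psi^{(n)}(y)\to\psi^\rho(y)$ and $\partial\psi^{(n)}(y)-p^y\to0$ in $L^1$.
\end{lemma}

\begin{proof}
By continuity we may take $y$ to be a step path. Let $p_k$ be the value of $p^y$ on the $k$-th step. Let $\langle\cdot\rangle_A$ be the Gibbs measure at $(0,y)$ for $P^{(n)}$. Let $\langle\cdot\rangle$ be that for the product of the measures $e^{h_d(y_d)}\pi_d$. The normalized multipliers $h_d$ are bounded uniformly in $y$. Their sum over the sites thus varies by $O(n^{3/4})$ on $A$, and the density of $\langle\cdot\rangle_A$ with respect to $\langle\cdot\rangle$ is at most $e^{Cn^{3/4}}/\langle\mathbf 1_A\rangle$.

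For a product measure, the cascade recursion factorizes over sites (see \cite{Pan13,DM}). Under $\E\langle\cdot\rangle$, the spins are therefore independent, with laws $\rho_d$ by Lemma~\ref{l.mult}. Given $\omega\wedge\omega'=k$, the pairs $(\si_i,\si_i')$ are independent and $R_n(\si,\si')$ has mean $p_k$. The first fact shows that $\langle\mathbf 1_A\rangle\ge1/2$ with probability $1-o(1)$. The second and Hoeffding's inequality then give, for every $\eps>0$,
\[
\E\big\langle\mathbf 1\{|R_n(\si,\si')-p_{\omega\wedge\omega'}|>\eps\}\big\rangle_A\le o(1)+Ce^{2Cn^{3/4}-n\eps^2/C}\to0.
\]
This proves the convergence of the derivatives. By Sanov's theorem, $\psi^{(n)}(0)$ tends to the relative entropy $\sum_d\la_dH(\rho_d\,|\,\pi_d)=\psi^\rho(0)$. Integrating the derivatives along the segment from $0$ to $y$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
\emph{Step 1: upper bound.}
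Let $\al=\al^y$ minimize $G$. Let $\rho_d$ be the law $\E\langle\cdot\rangle_{T_d}$ associated with $y_d$ and $h=0$. For this $\rho$ the multipliers at $y$ vanish, so \eqref{e.mult} gives
\begin{equation}\label{e.above}
\psi^\rho(y')\le\cE(\al)+\int\chi_\al(y')\qquad\text{for all }y'\in\cQ_T.
\end{equation}
Restricting each block of $n$ spins to $A$ can only increase $\bar F_N$. By Theorem~\ref{t.crit} and Lemma~\ref{l.block}, there is $q'\in\cQ_T$, depending on $n$, such that, with $p=p^{q'}$,
\[
\limsup_{N\to\infty}\bar F_N(t,q)\le\psi^\rho(q')+\int p\cdot(q-q')+t\int\xi(p)+o_n(1).
\]
Let $y'(u)$ be the largest maximizer in the definition of $(\chi_\al)_T^*(p(u))$. This is an increasing path. By \eqref{e.subgrad} and \eqref{e.above},
\[
\psi^\rho(q')-\int p\cdot q'\le\psi^\rho(y')-\int p\cdot y'\le\cE(\al)-\int(\chi_\al)_T^*(p).
\]
Using \eqref{e.local} and letting $n\to\infty$, we obtain $\limsup\bar F_N(t,q)\le G(\al)=g$.

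\medskip\noindent\emph{Step 2: lower bound.}
Let $\bar F_{N,\rho}$ be the free energy for the restriction of $P_N$ to the configurations with empirical laws $\rho=(\rho_d)$. There are polynomially many such $\rho$. The cascade recursion gives $-N\bar F_N=\E Y$, where $Y$ is obtained from the log-partition function at a leaf by applying $\zeta_k^{-1}\log\E_k\exp(\zeta_k\,\cdot)$ for $k=K,\dots,1$. Here $\E_k$ averages the Gaussian field at depth $k$. Define $Y_\rho$ in the same way. Since $\ell^r$ norms decrease with $r$, induction gives $e^{\zeta_1Y}\le\sum_\rho e^{\zeta_1Y_\rho}$. Each $Y_\rho$ is an $O(\sqrt N)$-Lipschitz function of standard Gaussians, so Gaussian concentration yields
\[
\bar F_N(t,q)\ge\min_\rho\bar F_{N,\rho}(t,q)-o(1).
\]

Pass to a subsequence along which $\bar F_N(t,q)$ tends to its lower limit, the minimizers $\rho_N$ tend to some $\rho$, and the equi-Lipschitz functions $\bar F_{N,\rho_N}(0,\cdot)$ tend to some $\tilde\psi$. For functions $h_d$ on the full support of $\pi_d$, tilting and then dropping the constraint gives
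\[
\bar F_{N,\rho_N}(0,y)\ge\sum_d\la_d\big(\psi_d^{h_d}(y_d)+\rho_{N,d}(h_d)\big).
\]
Let $N\to\infty$, and then send $h_d$ to $-\infty$ off the support of $\rho_d$. This shows that $\tilde\psi\ge\psi^\rho$.

Apply Lemma~\ref{l.fixed} to $y\mapsto\chi^{y,\rho}$, and let $p=p^{q'}$. The affine function
\[
(s,y)\mapsto\psi^\rho(q')+\int p\cdot(y-q')+s\int\xi(p)
\]
is a classical solution. By \eqref{e.subgrad}, it lies below $\tilde\psi$ at $s=0$. Theorem~\ref{t.lower} and the comparison principle give
\[
\liminf_{N\to\infty}\bar F_N(t,q)\ge\psi^\rho(q')+\int p\cdot(q-q')+t\int\xi(p).
\]
By \eqref{e.fixed} and the first part of \eqref{e.mult}, the right side is at least $G(\al^{q',\rho})\ge g$.
\end{proof}

\section{Ising spins with external fields}\label{s.ising}

\subsection{Convexity in the logarithm of the path}

\begin{proposition}\label{p.log}
Consider one species with $\pi$ supported on $\{-1,1\}$, and let $T>0$. There is $c>0$ such that the following holds for all $y,z\in\cQ$ bounded by $T$. The path $p=\partial\psi(z)$ satisfies $p\ge cz$, and if $y\ge pz$, then
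\begin{equation}\label{e.log}
\psi(y)\ge\psi(z)+\int pz\log\frac yz+c\int(y-z)^2,
\end{equation}
where the first integrand is zero on $\{z=0\}$.
\end{proposition}

\begin{proof}
By symmetry we may write $\pi(\pm1)\propto e^{\pm h}$ with $h\ge0$. Enlarging $T$, we first consider a step path with values $0<y_1<\dots<y_K<T$, taken on intervals of lengths $w_1,\dots,w_K$. Let $p_k$ be the value of its derivative on the $k$-th step.

Shift $x$ by $h$, so that $X_0=h$, and let primes denote $x$-derivatives. Set $m=\Phi'$, $b=2\zeta m$ and $\cL=\partial_s+\partial_x^2+b\,\partial_x$. Fix $k$ and let $\tau=y_k$. Then $p_k=\Pi(0,h)$, where
\begin{equation}\label{e.system}
\cL m=0,\quad m(T,\cdot)=\tanh,\qquad\cL\Pi=0,\quad\Pi(\tau,\cdot)=m(\tau,\cdot)^2.
\end{equation}
The function $m$ is odd and increasing in $x$, and $\Pi$ is even. Both have bounded $x$-derivatives of all orders.

We use the following maximum principle on a strip $[0,S]\times\R_+$. Suppose that $v$ is continuous with at most linear growth, and that $\partial_sv+v''+\beta v'+\gamma v\le0$ for $x>0$ between the jumps of $\zeta$, with $\beta$ bounded above and $\gamma$ bounded. If $v\ge0$ on $\{s=S\}\cup\{x=0\}$, then $v\ge0$. To see this, add $\eps e^{M(S-s)}(1+x^2)$ with $M$ large. All signs below refer to $x\ge0$.

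\medskip\noindent\emph{Step 1: monotonicity.}
We have $\cL\Pi'+b'\Pi'=0$ and $\cL m''+3b'm''=0$, so $\Pi'\ge0$ and $m''\le0$. Consider \eqref{e.system} with a larger coefficient $\tilde\zeta\ge\zeta$ and a larger odd increasing terminal condition. Then $v=\tilde m-m$ satisfies
\[
\tilde\cL v+2\tilde\zeta m'v=-2(\tilde\zeta-\zeta)mm'\le0,
\]
so $\tilde m\ge m$. Next, $\tilde\cL(\tilde\Pi-\Pi)=-(\tilde b-b)\Pi'\le0$ on the whole line, so $\tilde\Pi\ge\Pi$.

Increasing $y_l$ decreases $\zeta$. Therefore
\begin{equation}\label{e.off}
\partial_lp_k\le0\qquad(l\ne k).
\end{equation}
Now let $a>1$. The data $(\zeta/a,\,a\tanh)$ produce the solution $(am,a^2\Pi)$. By Brownian scaling, the larger data $(\zeta,\,a\tanh(a\,\cdot))$ produce a solution with $\tilde\Pi(0,h/a)=a^2p_k(a^2y)$. Hence $p_k(a^2y)\ge\Pi(0,h/a)$. Differentiating at $a=1$,
\begin{equation}\label{e.scale}
2\sum_ly_l\,\partial_lp_k\ge-h\,\Pi'(0,h).
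\end{equation}

\medskip\noindent\emph{Step 2: dependence on the field.}
Let $V=\Pi'-x\Pi''$. Differentiating $\cL\Pi=0$ twice and using $V'=-x\Pi'''$, we find
\[
\cL V-\frac2xV'+\Big(2b'-\frac bx\Big)V=\Big(b'-\frac bx+xb''\Big)\Pi'.
\]
The right side is nonpositive, because $b$ is concave on $\R_+$ and vanishes at $0$. Also $V(s,0)=0$, and $V=2(m-xm')m'-2xmm''\ge0$ at time $\tau$. Thus $V\ge0$. Since $V=(2\Pi-x\Pi')'$, we obtain $2\Pi(0,h)-h\Pi'(0,h)\ge2\Pi(0,0)$.

Start $X$ from $0$. It\^o's formula gives $\Pi(0,0)=2\int_0^\tau\E[m'(s,X_s)^2]\d s$. As $\cL m'\le0$, we have $\E m'(s,X_s)\ge\E\cosh^{-2}X_T$. The last quantity is bounded below in terms of $T$, since $|X_T|\le2T+\sqrt2|B_T|$. Hence $\Pi(0,0)\ge c\tau$. Together with $\Pi'\ge0$ and \eqref{e.scale}, this gives
\begin{equation}\label{e.row}
p_k\ge cy_k,\qquad p_k+\sum_ly_l\,\partial_lp_k\ge cy_k.
\end{equation}

\medskip\noindent\emph{Step 3: the Hessian.}
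In the variables $\log y_k$, the gradient of $\psi$ is $(w_ky_kp_k)_k$ and its Hessian is $w_ky_k(y_l\partial_lp_k+\delta_{kl}p_k)$. By \eqref{e.off} and \eqref{e.row}, this symmetric matrix has nonpositive off-diagonal entries, and its $k$-th row sum is at least $cw_ky_k^2$. It therefore dominates $\mathrm{diag}(cw_ky_k^2)$. We apply Taylor's formula between $\log z$ and $\log y$, and use
\[
\int_0^1(1-s)\ell^2e^{2s\ell}\d s=\tfrac14(e^{2\ell}-1-2\ell)\ge\tfrac14(e^\ell-1)^2.
\]
This gives \eqref{e.log}, with $c/4$ in place of $c$, for all such step paths on a common partition.

By approximation, $p\ge cz$ holds for all paths, and \eqref{e.log} holds for all paths bounded away from zero. In general, apply it to $y+\eps$ and $z+\eps$. Since $y\ge pz\ge cz^2$, the function $z\log(y/z)$ is bounded. Moreover $|\log\frac{y+\eps}{z+\eps}|$ is at most $\log(1+T/\eps)$, and at most $|\log(y/z)|$ where $z>0$. We conclude by dominated convergence.
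\end{proof}

\subsection{Proof of Theorem~\ref{t.ising}}
Write $F=\lim\bar F_N$, which is given by Theorem~\ref{t.main}.

\medskip\noindent\emph{Step 1: some critical value is at least $F(t,q)$.}
Apply Lemma~\ref{l.fixed} to $y\mapsto\chi^y$. Then $p=\partial\psi(q')$, and $G(\al^{q'})=\cJ_{t,q}(q',p)$ by (F1). For a.e.\ $u$, the point $p(u)$ is a maximizer in \eqref{e.local} for $\chi=\chi^{q'}$. By (F3), $\chi$ is strictly convex on $[0,T]$, so $\chi_T^*$ is differentiable with $\nabla\chi_T^*(p(u))=q'(u)$. Also $p_d<\la_d$.

Where $p_d>0$, the first-order condition is $q_d'=q_d+t\partial_d\xi(p)$. Where $p_d=0$, we have $q_d'=0$ and the condition is $q_d+t\partial_d\xi(p)\le0$, so the same identity holds. Thus $(q',p)$ is a critical point, and its value is $G(\al^{q'})\ge F(t,q)$.

\medskip\noindent\emph{Step 2: a lower bound at any critical point.}
Let $(q',p)$ be any critical point, and let $\al\in\Mart$. Write $\chi_\al=\sum_d\la_d\chi_d$ and $r_d=p_dq_d'$. By Proposition~\ref{p.log}, $r_d$ vanishes only where $q'_d$ does. At such points set $y_d=\tilde p_d=0$. Elsewhere, let $y_d$ minimize $x\mapsto\la_d\chi_d(x)-r_d\log x$ over $(0,T_d]$, and set $\tilde p_d=r_d/y_d$.

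Since $r_d$ is increasing, so is $y_d$. The first-order condition shows that $\tilde p_d\le\la_d$; when $y_d=T_d$, this follows instead from $\tilde p_d\le p_d$. In particular $y_d\ge r_d/\la_d$. The same condition gives
\begin{equation}\label{e.conj}
(\chi_\al)_T^*(\tilde p)=\tilde p\cdot y-\chi_\al(y)=p\cdot q'-\chi_\al(y).
\end{equation}

For fixed $u$, the series $\Xi(x)=q(u)\cdot x+t\xi(x)$ has nonnegative coefficients, and $p_d\,\partial_d\Xi(p)=r_d$. A monomial that is nonzero at $p$ involves only coordinates with $r_d>0$. Applying $e^s\ge1+s$ to each monomial, we get
\begin{equation}\label{e.Xi}
\Xi(\tilde p)\ge\Xi(p)+\sum_{d:\,r_d>0}r_d\log\frac{q_d'}{y_d}+\frac\eps2|\tilde p-p|^2,\qquad\eps=\min_dq_d(0).
\end{equation}
Here we used $\tilde p_d/p_d=q_d'/y_d$. The last term comes from the linear monomials, as $a-b-b\log(a/b)\ge(a-b)^2/2$ for $a,b\in(0,1]$.

Let $T$ also be admissible for another pair $(\tilde t,\tilde q)$, and let $\tilde G$ be the corresponding functional. Use $\tilde p$ as a competitor in \eqref{e.local}, and then apply \eqref{e.conj}, \eqref{e.Xi} and \eqref{e.log}. The logarithms cancel, and we obtain
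\begin{multline}\label{e.key}
\tilde G(\al)\ge\cJ_{t,q}(q',p)+\Big[\cE(\al)+\int\chi_\al(y)-\psi(y)\Big]+c\|y-q'\|_{L^2}^2\\
+\frac\eps2\|\tilde p-p\|_{L^2}^2+(\tilde t-t)\int\xi(\tilde p)+\int\tilde p\cdot(\tilde q-q).
\end{multline}
The bracket is nonnegative by (F1).

\medskip\noindent\emph{Step 3: proof of (1).}
Take $(\tilde t,\tilde q)=(t,q)$ in \eqref{e.key}. Every critical value is then at most $F(t,q)$, and by Step~1 one of them equals $F(t,q)$. Let $(q',p)$ have this value and let $\al$ minimize $G$. Then $y=q'$ and the bracket vanishes, so $\al=\al^{q'}$ by (F1). The minimizer is thus unique.

If $(q'',p'')$ also has the value $F(t,q)$, then $\al^{q''}=\al^{q'}$. By (F1), each $\psi_d$ lies below its chord on the segment between the laws of $q_d'(U)$ and $q_d''(U)$. Strict concavity forces $q''=q'$.

\medskip\noindent\emph{Step 4: proof of (2).}
Suppose that $q_d\ge\eps>0$ for all $d$, and use the critical point from (1). Minimizing \eqref{e.key} over $\al$ and using Young's inequality, we get
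\[
F(\tilde t,\tilde q)\ge F(t,q)+(\tilde t-t)\int\xi(\bar p)+\int\bar p\cdot(\tilde q-q)-\frac C\eps\big(|\tilde t-t|^2+\|\tilde q-q\|_{L^2}^2\big),
\]
where $C$ does not depend on $T$. The increasing paths in $[0,\la]$ form a compact set. The inequality therefore extends, with some such path $\bar p$, to all $q,\tilde q\in\cQ_2^D$ with $q_d\ge\eps$.

Let $F^\eps(t,q)=F(t,q+(\eps,\dots,\eps))$, and suppose that $F^\eps-\varphi$ has a local maximum at a point with $t>0$. By the last inequality, $\partial_t\varphi=\int\xi(\bar p)$ there, and $\int(\partial_q\varphi-\bar p)\cdot\kappa\ge0$ for all $\kappa\in\cQ_2^D$. By \eqref{e.mono}, $F^\eps$ is a subsolution. Since $F^\eps(0,\cdot)\le\psi+\eps$, comparison gives $F^\eps\le f+\eps$. Hence $F\le f$, and Theorem~\ref{t.lower} gives the reverse inequality. \qed

\section{Counterexamples}\label{s.counter}

\subsection{A criterion}
Let $a,b$ be polynomials on $\R^{D-1}$ with nonnegative coefficients and $a(0)=0$. Fix $C\in[0,1/8]$, $\theta\in(0,\infty)^{D-1}$ and a law $\pi_D$, and set
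\[
\xi_0(r,p)=a(r)+b(r)p+Cp^2.
\]
For a large integer $L$, consider the model with
\[
\la=\frac{(1,\dots,1,L)}{L+D-1},\qquad\xi(x)=\la_D\,\xi_0\Big(\frac{x_1}{\la_1},\dots,\frac{x_D}{\la_D}\Big),
\]
in which, for $d<D$, the law $\pi_d$ is supported on $\{0,1\}$ with $\pi_d(0)=e^{-L\theta_d}$.

Let $\kappa\in C^2(\R_+)$ satisfy $0\le\kappa'\le1$ and $\kappa''\le K$, and let $2CKs<1$. The equation $p=\kappa'(x+2Csp)$ has a unique solution, and we set
\[
\kappa_s(x)=\kappa(x+2Csp)-Csp^2.
\]
Then $\kappa_s'(x)=p$, $\partial_s\kappa_s=C(\kappa_s')^2$ and $\kappa_s''\le K/(1-2CKs)$. If $\kappa$ is convex, so is $\kappa_s$.

Let $\psi_\circ(y)$ be the value of $\psi_D$ at the constant path $y$. Let $\kappa^y=\chi_D^y-\chi_D^y(y)+\psi_\circ(y)$, where the martingale is run for all times. By (F1)--(F3), $\kappa^y$ is convex with $(\kappa^y)''\le2$, and $\psi_D(q_D)\le\int\kappa^y(q_D)$ for every path $q_D$. Moreover $\kappa^y$ is tangent to $\psi_\circ$ at $y$, so $\psi_\circ''\le2$. We can thus define $\hat\psi=(\psi_\circ)_1$ and
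\[
\Gamma(r)=\sum_{d<D}\theta_d(1-r_d)+a(r)+\hat\psi(b(r)),\qquad r\in[0,1]^{D-1}.
\]

\begin{proposition}\label{p.criterion}
Suppose that $r^0$ and $r^1$ both minimize $\Gamma$, and let $p^i=\hat\psi'(b(r^i))$. Suppose that for some convex combination $(\bar r,\bar p)=\sum_i\omega_i(r^i,p^i)$,
\begin{equation}\label{e.chord}
\xi_0(\bar r,\bar p)<\sum_i\omega_i\,\xi_0(r^i,p^i).
\end{equation}
Then $f(1,0)<\lim_{N\to\infty}\bar F_N(1,0)$ for all large $L$.
\end{proposition}

\begin{proof}
\emph{Step 1: the free energy.}
We may take $|I_{N,d}|=N\la_d$. Fix the configuration $\tau$ of the first $D-1$ species, and let $r_d$ be the fraction of ones in species $d$. Its reference weight is at most $\exp(-N\la_D\sum_d\theta_d(1-r_d))$. Let $Y_\tau$ be the log-partition function of the last species given $\tau$. This is a one-species model with covariance function $\xi_0(r,\cdot)$. Guerra's replica-symmetric bound \cite{Gue} gives, for every $p\ge0$,
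\[
-(N\la_D)^{-1}\E Y_\tau\ge a(r)+\psi_\circ(b(r)+2Cp)-Cp^2.
\]
For $p=\hat\psi'(b(r))$, the right side is $a(r)+\hat\psi(b(r))$. There are at most $e^{DN/L}$ configurations $\tau$. Each $Y_\tau$ is an $O(\sqrt N)$-Lipschitz function of standard Gaussians, uniformly in $L$. Therefore
\begin{equation}\label{e.Flow}
\la_D^{-1}\lim_{N\to\infty}\bar F_N(1,0)\ge\min\Gamma-O(L^{-1/2}).
\end{equation}

\medskip\noindent\emph{Step 2: the viscosity solution.}
For $r\in[0,1]^{D-1}$ and convex $\kappa$ as above, the function
\[
U_{r,\kappa}(s,q)=\sum_{d<D}\la_dr_d\int q_d+\la_D\Big(s\,a(r)+\int\kappa_s(q_D+s\,b(r))\Big)
\]
is a classical solution of the equation in \eqref{e.hj}, as long as $2CKs<1$. For $d<D$, keeping a single spin value gives $\psi_d(q_d)\le L\theta_d$ and $\psi_d(q_d)\le\int q_d-\log\pi_d(1)$. For large $L$, it follows that
\[
\psi_d(q_d)\le r_d\int q_d+(1-r_d)L\theta_d+1.
\]
Let $y^i=b(r^i)+2Cp^i$ and $\kappa^i=\kappa^{y^i}+\sum_d\theta_d(1-r_d^i)$. Then $\psi\le U_{r^i,\kappa^i}(0,\cdot)+\la_DD/L$. By comparison,
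\begin{equation}\label{e.two}
f(s,\cdot)\le U_{r^i,\kappa^i}(s,\cdot)+\la_DD/L\qquad(s\le1,\ i=0,1).
\end{equation}
By tangency at $y^i$, the function $s\mapsto\la_D^{-1}U_{r^i,\kappa^i}(s,0)$ has value $\min\Gamma$ and derivative $\xi_0(r^i,p^i)$ at $s=1$.

Now average the two bounds \eqref{e.two} at time $1-s$, with weights $\omega_i$. We get $f(1-s,\cdot)\le U_{\bar r,\tilde\kappa}(0,\cdot)+\la_DD/L$, where
\[
\tilde\kappa(x)=\sum_i\omega_i\Big((1-s)a(r^i)+\kappa^i_{1-s}\big(x+(1-s)b(r^i)\big)\Big).
\]
This function is convex with $\tilde\kappa''\le4$. As $s\to0$, we have $\tilde\kappa'(0)\to\bar p$ and
\[
\tilde\kappa(0)=\min\Gamma-s\sum_i\omega_i\xi_0(r^i,p^i)+o(s).
\]
A second comparison, over a time interval of length $s$, gives
\begin{align*}
\la_D^{-1}f(1,0)&\le s\,a(\bar r)+\tilde\kappa_s(s\,b(\bar r))+D/L\\
&=\min\Gamma+s\Big(\xi_0(\bar r,\bar p)-\sum_i\omega_i\xi_0(r^i,p^i)\Big)+o(s)+D/L.
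\end{align*}
The term $o(s)$ does not depend on $L$. Fix a small $s$, take $L$ large, and compare with \eqref{e.Flow}.
\end{proof}

\subsection{Proof of Theorem~\ref{t.counter}}

\emph{Two species.}
Let $\pi_2$ be uniform on $\{-1,0,1\}$ and $C=1/8$. Then $\hat\psi'(0)=\hat\psi(0)=0$, and $0<\hat\psi\le\log3$ on $(0,\infty)$. Since $\hat\psi(z)/z$ tends to zero at infinity, there is $M>0$ with $\hat\psi'(M)<\hat\psi(M)/M$. Hence
\[
\vartheta_\infty:=\sup_{0\le z<M}\frac{\hat\psi(M)-\hat\psi(z)}{M-z}>\hat\psi'(M).
\]
Choose $\eta\in(0,M)$ with $\hat\psi'<\vartheta_\infty-\eta$ on $[M-\eta,M]$. The minimum of $\hat\psi(z)-\vartheta_\infty z$ over $[0,M]$ is attained at $M$ and at some point of $[0,M-\eta]$.

Take $b(r)=2Mr$, $a(r)=(2r)^k$ and $\theta=2M\vartheta$, and use the variable $z=2Mr\in[0,2M]$. With $A(z)=(z/M)^k$, we have $\xi_0=zp+A(z)+Cp^2$, and $\Gamma$ equals $\hat\psi(z)+A(z)-\vartheta z$ up to a constant.

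Let $\vartheta=\vartheta_k$ be the value for which the minima of $\Gamma$ over $[0,M-\eta]$ and over $[M-\eta/2,2M]$ are equal. Let $z^0$ and $z^1$ attain them. The difference of these minima is monotone in $\vartheta$, with slope at least $\eta/2$ in absolute value. As $k\to\infty$, the term $A$ tends to $0$ on $[0,M)$ and to $\infty$ on $(M,2M]$. It follows that $\vartheta_k\to\vartheta_\infty$ and $z^1\to M$.

For large $k$, the function $\Gamma$ decreases on $[M-\eta,M-\eta/2]$, so $z^0$ and $z^1$ are global minimizers. They are interior points, because $\Gamma'(0)<0$. Thus $p^i+A'(z^i)=\vartheta_k$ for $i=0,1$. In particular, $p^0\to\vartheta_\infty$, $p^1\to\hat\psi'(M)$ and $A(z^1)=z^1A'(z^1)/k\to0$. With $\Delta z=z^0-z^1$ and $\Delta p=p^0-p^1$, we compute
\begin{align*}
\xi_0(z^0,p^0)&-\xi_0(z^1,p^1)-\nabla\xi_0(z^1,p^1)\cdot(\Delta z,\Delta p)\\
&=\Delta z\,\Delta p+A(z^0)-A(z^1)-A'(z^1)\Delta z+C(\Delta p)^2\\
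&=A(z^0)-A(z^1)-A'(z^0)\Delta z+C(\Delta p)^2 .
\end{align*}
This tends to $C(\vartheta_\infty-\hat\psi'(M))^2>0$. For a large fixed $k$, condition \eqref{e.chord} therefore holds when $\omega_0>0$ is small, and Proposition~\ref{p.criterion} applies.

\medskip\noindent\emph{Three species.}
Let $\pi_3$ be uniform on $\{-1,1\}$ and $C=0$, so that $\hat\psi(0)=0$ and $\hat\psi'(z)=2z+O(z^2)$. Take
\[
b(r)=\eps r_1,\qquad a(r)=\eps^2\big(\tfrac52r_1r_2+r_2^2\big),\qquad\theta_1=\tfrac94\eps^2,
\]
and choose $\theta_2=(\frac94+o(1))\eps^2$ so that $\Gamma(1,0)=\Gamma(0,1)$. As $\eps\to0$, the function $\eps^{-2}\Gamma$ converges in $C^1$ to
\[
\tfrac92-\tfrac94(r_1+r_2)+(r_1+r_2)^2+\tfrac12r_1r_2.
\]
On $[0,1]^2$, this is minimal exactly at $(1,0)$ and $(0,1)$, and at both points the inward partial derivatives equal $1/4$. So these two points minimize $\Gamma$ for small $\eps$. The quadratic form $\xi_0$ satisfies $\xi_0(1,-1,\hat\psi'(\eps))=(\frac12+o(1))\eps^2>0$. It is thus strictly convex on the relevant segment, and \eqref{e.chord} holds. This proves part (1).

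\medskip\noindent\emph{Non-uniqueness.}
In the model of part (2), setting all spins of the first species to zero shows that $\lim\bar F_N(t,0)\le\frac12\log2$. Suppose that the minimizer $\al$ is unique. It is of the form $\al^y$ by Lemma~\ref{l.equiv}, and exchanging $y_1$ and $y_2$ gives a minimizer too. Hence $\chi_\al(x)=\frac12(\chi_1(x_1)+\chi_1(x_2))$ for a single function $\chi_1$.

Let $z\le T_1$ be a constant and $\vartheta=\chi_1'(z)$. Taking $p=(\vartheta/2,\vartheta/2)$ in \eqref{e.local} gives
\[
S_t\chi_\al(0)\ge t\vartheta^2/4-\vartheta z+\chi_1(z)\ge\chi_1(z)-z^2/t.
\]
By (F1), with $Z$ a standard Gaussian,
\[
G(\al)\ge\psi_1(z)-z^2/t=\log2-\E\log\big(1+e^{\sqrt{2z}Z-z}\big)-z^2/t.
\]
Choose $z$ large, and then $t$ large; note that $T_1\ge t/2$. The right side then exceeds $\frac12\log2$, contradicting Theorem~\ref{t.main}. \qed

\end{document}
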